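\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate,hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\QQbar}{\overline{\mathbb{Q}}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\cris}{\mathrm{cr}}
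\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{The Hasse--Weil conjecture for Picard curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $L$-function of every Picard curve over a totally real field has a meromorphic continuation and satisfies the expected functional equation. To this end we show that an abelian threefold over such a field is potentially automorphic if its geometric endomorphism algebra is an imaginary quadratic field. The main step is an automorphy lifting theorem for $U(2,1)$ in irregular weight.
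\end{abstract}

\maketitle

\section*{Introduction}

Let $Y$ be a smooth projective curve of genus $g$ over a number field $F^+$ of degree $d$. Its first cohomology gives rise to a conductor $\mathfrak c$ and to an Euler product $L(Y,s)$, which converges for $\mathrm{Re}(s)>3/2$. Put
\[
 \xi(Y,s)=N^{s/2}\bigl((2\pi)^{-s}\Gamma(s)\bigr)^{gd}L(Y,s),
 \qquad N=\mathrm{Nm}(\mathfrak c)\,|\mathrm{disc}\,F^+|^{2g}.
\]
The \emph{Hasse--Weil conjecture}, in the form given by Serre \cite{Serre}, says that $\xi(Y,s)$ extends meromorphically to $\CC$ and that
\begin{equation}\label{eq:FE}
 \xi(Y,s)=\pm\,\xi(Y,2-s). \tag{$\ast$}
\end{equation}
The same statement makes sense for abelian varieties.

A \emph{Picard curve} is a curve of genus $3$ that has, over $\QQbar$, an equation $y^3=f(x)$ with $f$ separable of degree $4$. The conductors and Euler factors of these curves have been studied in detail \cite{BBW,BKSW,AFP}. Much of the interest of these invariants comes from \eqref{eq:FE}, which has remained open for the general Picard curve. The conjecture is known when the Jacobian has potential complex multiplication \cite{Yoshida}. Over totally real fields it is known in genus $1$ by Taylor \cite{Taylor02}, building on the work of Wiles, and in genus $2$ by Boxer, Calegari, Gee and Pilloni \cite{BCGP}. These results reach only Picard curves with extra endomorphisms. Beyond them, the closest work is that of Berger and Klosin \cite{BK}. Under additional hypotheses they prove that certain Picard curves over $\QQ$ with a rational $p$-isogeny are $p$-adically modular, which does not yet give information on the complex $L$-function.

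\bigskip
Our main result (Theorem \ref{thm:picard}) states that \emph{the Hasse--Weil conjecture holds for every Picard curve over every totally real field}. We deduce it from Theorem \ref{thm:potential}, which gives the potential automorphy of every abelian threefold over a totally real field whose geometric endomorphism algebra is an imaginary quadratic field. As usual with potential automorphy, we obtain meromorphic continuation and do not exclude poles.

The Galois representations in question have dimension $3$ and Hodge--Tate weights $0,1,1$, as we recall in Section \ref{sec:prelim}. Because one weight is repeated, the corresponding automorphic forms occur in $d+1$ degrees of coherent cohomology, and the Taylor--Wiles method does not apply to them directly. We follow the plan that \cite{BCGP} introduced for $\mathrm{GSp}_4$. One treats one $p$-adic place at a time with the balanced modules of Calegari and Geraghty \cite{CG}, and then glues the resulting $p$-adic forms.

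In Section \ref{sec:varieties} we set up the higher Hida theory that is needed. This theory originates in \cite{Pilloni,BP}, and was studied for Picard modular surfaces in \cite{Nguyen,Oh}. The version used here (Proposition \ref{prop:control}) has a short proof and is valid in the irregular weight itself. Section \ref{sec:doubling} contains the geometric core of the paper. It is a doubling statement in the spirit of \cite{Wiese,CG,BCGP}, which we prove by comparing two Cartier operators along a Hasse divisor. The same statement yields the gluing.

The lifting theorem is Theorem \ref{thm:lifting}. In \cite{BCGP} the unit roots of Frobenius at $p$ are assumed to be distinct modulo $p$, and the Weil bounds supply such primes. For a Picard curve the corresponding condition is that $p$ does not divide a certain integer of size $p^2$, so the Weil bounds do not suffice. We therefore assume only that the roots are distinct in characteristic $0$. We invert their differences after patching, and run Taylor's Ihara avoidance argument \cite{Taylor08} on the resulting open set. In Section \ref{sec:potential} we conclude with Taylor's method of switching primes \cite{Taylor02,HSBT}.

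\subsection*{Notations and conventions}

Throughout, $E\subset\CC$ is an imaginary quadratic field, $F^+$ is a totally real field of degree $d$, and $F=EF^+$. We write $c$ for complex conjugation and $\Sigma$ for the set of $E$-embeddings $F\to\CC$. A finite place $w$ of $F$ is \emph{split} if it is split over $F^+$, and $q_w$ is its norm. For every prime $p$ we fix an isomorphism $\QQbar_p\cong\CC$. If $p$ splits completely in $F$, this identifies $\Sigma$ with a set of $d$ places above $p$.

Frobenius elements are geometric. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$, and $\lambda(a)$ is the unramified character that sends Frobenius to $a$. For an irreducible smooth representation $\Pi_w$ of $\GL_3(F_w)$ we let $\rec(\Pi_w)$ be the Langlands parameter of $\Pi_w\otimes|\det|^{-1}$. Finally, $\OO$ is the ring of integers of a finite extension of $\QQ_p$, enlarged whenever necessary, with uniformizer $\varpi$ and residue field $\FF$.

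\section{Picard curves and automorphic representations}\label{sec:prelim}

\subsection{Abelian threefolds of Picard type}

\begin{definition}
An abelian threefold $A$ over $F^+$ is \emph{of Picard type} if $\End^0(A_{\QQbar})$ contains a Galois-stable copy of $E$ whose two embeddings occur in the Lie algebra with multiplicities $1$ and $2$. It is \emph{generic} if $\End^0(A_{\QQbar})=E$.
\end{definition}

When $\End^0(A_{\QQbar})=E$ the condition on the Lie algebra is automatic, since multiplicities $0$ and $3$ force complex multiplication.

\begin{lemma}\label{lem:cases}
The Jacobian $J$ of a Picard curve over $F^+$ satisfies one of the following.
\begin{enumerate}[(a)]
\item $J$ has complex multiplication over $\QQbar$.
\item $J$ is isogenous over $F^+$ to the product of an elliptic curve and an abelian surface.
\item $J$ is generic of Picard type for $E=\QQ(\zeta_3)$.
\end{enumerate}
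\end{lemma}

\begin{proof}
By \cite[Section 1]{BKSW}, the curve is a twist of $y^3=x^4-1$ or has an equation $y^3=f(x)$ over $F^+$. In the first case it is geometrically a quotient of a Fermat curve, so (a) holds. In the second case $E$ is a Galois-stable subfield of $D=\End^0(J_{\QQbar})$. Its commutant $D'$ is a semisimple $E$-subalgebra of $M_3(E)$. If $D'$ contains a commutative semisimple algebra of degree $3$, then (a) holds. Otherwise $D'=E\times E$ or $D'=E$. The two primitive idempotents of $E\times E$ have different ranks, so they are Galois invariant and (b) holds. If $D'=E$, then $D$ is $E$ or a quaternion algebra over $\QQ$. The latter cannot act on an abelian threefold.
\end{proof}

Let $A$ be of Picard type. The trace on the Lie algebra shows that the action of $E$ is defined over $F$ and is conjugated by $c$. Hence $H^1(A_{\QQbar},\QQbar_p)=\Ind_F^{F^+}\rho_{A,p}$ for a compatible system $\rho_{A,p}:G_F\to\GL_3(\QQbar_p)$. We choose it to have Hodge--Tate weights $0,1,1$ at every element of $\Sigma$, and write $P_w\in\OO_E[X]$ for its Frobenius polynomials. Fix an algebraic Hecke character $\psi$ of $E$ with $\psi\psi^c=\epsilon^{-1}$ and Hodge--Tate weight $1$ at the given embedding. Put
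\[
 r_{A,p}=\rho_{A,p}\otimes\psi .
\]
This representation has weights $1,2,2$ at $\Sigma$, and $r_{A,p}^c\cong r_{A,p}^\vee\epsilon^{-2}$.

\begin{definition}
Suppose that $p$ splits completely in $F$, and let $v\in\Sigma$. A representation $r:G_F\to\GL_3(\QQbar_p)$ is \emph{separated} at $v$ if there is an exact sequence
\[
 0\to\epsilon^{-1}\lambda(\gamma)\to r|_{G_{F_v}}\to\epsilon^{-2}\lambda(\alpha)\oplus\epsilon^{-2}\lambda(\beta)\to0
\]
with pairwise distinct $p$-adic units $\alpha,\beta,\gamma$. A representation $\Pi_v$ of $\GL_3(F_v)$ is \emph{separated} if it is unramified and $\rec(\Pi_v)$ has Frobenius eigenvalues $p\gamma,p^2\alpha,p^2\beta$ for three such units.
\end{definition}

The reductions of $\alpha,\beta,\gamma$ are allowed to coincide.

\begin{lemma}\label{lem:primes}
Let $A$ be of Picard type, and consider primes $p$ that split completely in $F$ and at which $\psi$ is unramified.
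\begin{enumerate}[(a)]
\item If $A$ has good ordinary reduction at $v\in\Sigma$ and $P_v$ is separable, then $r_{A,p}$ is separated at $v$.
\item If $A$ is generic, then for infinitely many $p$ the hypotheses of (a) hold at all $v\in\Sigma$ and the image of $\bar\rho_{A,p}$ contains $\SL_3(\FF_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The connected-\'etale sequence gives the required extension. The numbers $p\gamma,p^2\alpha,p^2\beta$ are the roots of $P_v$ multiplied by $\psi(v)$. They are distinct and have the same complex absolute value, so $\alpha,\beta,\gamma$ are distinct.

(b) By Faltings, $\rho_{A,\ell}$ is irreducible on every open subgroup. The derived group of its connected monodromy group is therefore $\SL_3$ or $\mathrm{SO}_3$. The Hodge--Tate cocharacter $(0,1,1)$ rules out $\mathrm{SO}_3$. By Larsen's maximality theorem \cite[Theorem 3.17]{Larsen}, the statement on the image holds outside a set of density zero.

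The rest is the standard argument of Serre and Ogus. Let $v$ be a place of degree one above $p$, let $g=\rho_{A,\ell}(\Frob_v)$, and let $a=\tr g\in\OO_E$. If $a$ is prime to $p$, then the Newton slopes are $0,1,1$ up to duality, and $A$ is ordinary at $v$. Otherwise $\tr(g)\tr(g^{-1})=a\bar a/p$ is an integer between $0$ and $9$. This condition, like the inseparability of $P_v$, defines a proper closed subset of every coset of $\SL_3$. By Chebotarev's theorem both occur with density zero.
\end{proof}

\subsection{The unitary group}

\begin{definition}
Let $\kappa=(k_v)_{v\in\Sigma}$ with $k_v\ge2$. A cuspidal automorphic representation $\Pi$ of $\GL_3(\mathbb A_F)$ has \emph{weight $\kappa$} if $\Pi^c\cong\Pi^\vee$ and the parameter of $\Pi\otimes|\det|^{-1}$ at each embedding $v\in\Sigma$ is the sum of the characters $z^{-a}\bar z^{a-2}$ for $a=1,2,k_v$. It has \emph{weight $2$} if all $k_v$ equal $2$.

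We call $r:G_F\to\GL_3(\QQbar_p)$ \emph{automorphic} if there is a $\Pi$ of weight $2$ such that $r$ and $\rec(\Pi_w)$ have the same Frobenius polynomial at almost all split $w$. We call $A$ automorphic if $r_{A,p}$ is. This does not depend on $p$.
\end{definition}

Let $\mathbf G$ be the quasi-split unitary group in three variables for $F/F^+$. It has signature $(2,1)$ at all real places. We need the following known results.

\begin{theorem}\label{thm:known}
Let $\pi$ be a discrete automorphic representation of $\mathbf G$ with the infinitesimal character of a holomorphic form of scalar weight $\kappa$. Let $\Pi$ be its base change to $\GL_3(\mathbb A_F)$.
\begin{enumerate}[(a)]
\item Either $\Pi$ has an algebraic Hecke character as an isobaric summand, or $\Pi$ is cuspidal of weight $\kappa$. Every cuspidal $\Pi$ of weight $\kappa$ occurs.
\item If $\Pi$ is cuspidal, then the representations with base change $\Pi$ are all members of the restricted product of the local $L$-packets. Each is cuspidal and has multiplicity one. At a split place the packet is $\{\Pi_w\}$. At an inert place where $\Pi$ is unramified, it has exactly one spherical member.
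\item If $\Pi$ is cuspidal, then each archimedean packet has exactly one holomorphic member. Its $\bar\partial$-cohomology in weight $k_v$ is a line in degree $0$. For $k_v\ge3$ the other members have no such cohomology. For $k_v=2$ there is one other member, and its cohomology is a line in degree $1$.
\item If all $k_v\ge3$, then there is a semisimple $r_p(\Pi):G_F\to\GL_3(\QQbar_p)$ that agrees with $\rec(\Pi_w)$ up to semisimplification at all $w\nmid p$, and is unramified there if $\Pi_w$ is. If $\Pi$ is cuspidal, then the agreement includes the monodromy operator. If moreover $p$ splits completely in $F$ and $\Pi_v$ has an Iwahori-fixed vector for some $v\in\Sigma$, then $r_p(\Pi)$ is semistable at $v$, with weights $1,2,k_v$ and the Frobenius eigenvalues of $\rec(\Pi_v)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (a) and (b) are Rogawski's classification \cite[Chapters 12 and 13]{Rogawski}. A cuspidal $\Pi$ with integral infinitesimal character is tempered at infinity, by the Jacquet--Shalika bound. Conversely, if $\Pi$ has weight $\kappa$, then its central character is trivial on $\mathbb A_{F^+}^\times$, as one sees at infinity. This is the condition for descent. Part (c) is the computation of the cohomology of discrete series and their nondegenerate limits \cite[Theorem 3.2.1]{BHR}. For (d), apply \cite[Theorem 2.1.1]{BLGGT} to twists of the isobaric summands of $\Pi$.
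\end{proof}

\section{Picard modular varieties}\label{sec:varieties}

From now until the end of Section \ref{sec:lifting}, the prime $p\ge5$ splits completely in $F$.

\subsection{Integral models}

Let $K^p$ be a neat level for $\mathbf G$ away from $p$. The Shimura variety of level $K^p\prod_{v\in\Sigma}\GL_3(\ZZ_p)$ has a smooth model $\Sh$ over $\OO$ of relative dimension $2d$. It is obtained from a PEL moduli problem by fixing an auxiliary CM abelian variety \cite{RSZ}. It carries an abelian scheme $\mathcal A$ with an action of $\OO_F$ such that $\G_v=\mathcal A[v^\infty]$ has dimension $1$ and height $3$ for each $v\in\Sigma$. An isogeny with source $\G_v$ defines a new point of $\Sh$, after a dual modification at $v^c$. Let $\omega_v$ be the conormal bundle of $\G_v$, and put $\omega^\kappa=\bigotimes\omega_v^{k_v}$.

If $K^p$ is not neat, we choose a prime $\ell\ge5$, prime to the level, that splits completely in $F$ and is a primitive root modulo $p$. We add a full level $\ell$ structure and take invariants under $\GL_3(\FF_\ell)^d$ in all cohomology groups. This group has order prime to $p$, so nothing below is affected.

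We recall the structure of the special fiber \cite{HT,GK}. By Serre--Tate theory, the formal neighborhood of a point is the product of the deformation spaces of the $\G_v$. The closed stratum on which the connected part of each $\G_v$ has height at least $n_v$ is smooth of codimension $\sum(n_v-1)$. The Hasse invariant $h_v$ is a section of $\omega_v^{p-1}$ whose divisor is the smooth stratum $D_v$ where $\G_v$ is not ordinary. The boundary of the minimal compactification $\Sh^*$ is finite over $\OO$, and we call its points cusps. They lie in the ordinary locus. Every open stratum of $\Sh^*_\FF$ is affine.

For $I\subset\Sigma$ consider the scheme over $\Sh$ that classifies finite flat subgroups
\[
 H_{2,v}\subset\G_v[p]\quad(v\in I),\qquad
 H_{1,v}\subset H_{2,v}\subset\G_v[p]\quad(v\notin I),
\]
with $H_{j,v}$ of order $p^j$. It is finite flat over $\Sh$ and \'etale locally a product of semistable $\ZZ_p$-schemes, tensored with $\OO$. In particular it is normal with reduced special fiber. For $I=\emptyset$, at a point where all $\G_v$ are connected, it has formal coordinates $x_{1,v},x_{2,v},x_{3,v}$ subject only to
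\begin{equation}\label{eq:localmodel}
 x_{1,v}x_{2,v}x_{3,v}=p\qquad(v\in\Sigma).
\end{equation}
These coordinates are the differentials of the isogenies $\G_v\to\G_v/H_{1,v}\to\G_v/H_{2,v}\to\G_v$, see \cite[Section 3]{TY}. Let $Z_I$ be the normalization of $\Sh^*$ in this scheme.

Let $H$ be the smallest of the given subgroups at $v$, and let $B_v$ be the divisor of the differential of $\G_v/H\to\G_v/\G_v[p]$. On the ordinary locus $B_v$ is locally $0$ or $\mathrm{div}(p)$. Punctured neighborhoods of the cusps in the special fiber are connected, by Grothendieck's connectedness theorem. Hence $B_v$ extends to a Cartier divisor on $Z_I$. Put
\[
 B=\sum_vB_v,\qquad X_I=Z_I\setminus B .
\]
The schemes $X_I$ and $Z_I$ have the same generic fiber. Away from the cusps $X_\Sigma$ classifies \'etale quotients of the $\G_v[p]$ of order $p$, so it is \'etale over $\Sh$. Modulo $\varpi^n$, the scheme $X_I$ is the complement in $X_\Sigma$ of the divisors $D_v$ with $v\notin I$, and $H_{1,v}$ is the multiplicative subgroup. This is clear away from the cusps and follows at the cusps by normality.

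\begin{lemma}\label{lem:geometry}
Let $v\in\Sigma$.
\begin{enumerate}[(a)]
\item The schemes $X_{\emptyset,\FF}$ and $D_v\cap X_{\{v\}}$ are affine.
\item Let $W=X_{\{v\},\FF}$, or let $W=D_w\cap X_{\{v,w\}}$ for some $w\in\Sigma\setminus\{v\}$. Then every irreducible component of $W$ meets $D_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each of these schemes is open and closed in the preimage of an open stratum of $\Sh^*_\FF$ under a finite map.

(b) Open strata are affine, so a component of positive dimension of a closed stratum meets a smaller stratum. By induction it contains a point where all $\G_u$ are connected. Taking $H_{1,u}$ to be the kernel of Frobenius identifies $X_{\Sigma,\FF}$, away from the cusps, with the locus in $Z_\emptyset$ where $x_{1,u}=0$ and $x_{3,u}\ne0$ for all $u$. On this locus $D_u$ is given by $x_{2,u}=0$. The closure in $Z_\emptyset$ of a component of $W$ maps onto a component of a closed stratum. It therefore contains a point with coordinates \eqref{eq:localmodel}, where it is a coordinate subspace. This subspace contains points with $x_{2,v}=0$ at which all its other coordinates are nonzero. Such points lie in $W\cap D_v$.
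\end{proof}

Let $\cS^\kappa$ be the sheaf of cusp forms on $Z_I$. It is the direct image of $\omega^\kappa(-\partial)$ from a toroidal compactification with boundary $\partial$. By a theorem of Lan \cite[Section 8]{Lan}, the higher direct images of $\omega^\kappa(-\partial)$ vanish. The same then holds modulo $\varpi$. We write $\cS=\cS^{(2,\dots,2)}$.

\subsection{Hecke operators}

At a split place $w$ where the level is maximal, let $T_{w,j}$ be the sum of the pullbacks along the isogenies whose kernel is a $j$-dimensional subspace of $\mathcal A[w]$. For $w\nmid p$ we call these the \emph{tame} operators. We identify the local unitary group with $\GL_3(F_w)$ in such a way that $\rec(\Pi_w)$ has Frobenius polynomial
\begin{equation}\label{eq:heckepoly}
 X^3-T_{w,1}X^2+q_wT_{w,2}X-q_w^3T_{w,3}.
\end{equation}
With this normalization, sections of $\omega^\kappa$ are the holomorphic forms of weight $\kappa$ in Theorem \ref{thm:known}. The sign of the weight is fixed by the center, which acts on $\omega_v$ through the embedding $v$.

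Fix $v\in\Sigma$ and drop it from the notation where possible. Let $\varphi_C:\G\to\G/C$ be the quotient map. On the generic fiber of $Z_I$ we define
\begin{align*}
 U_1f&=p^{-1}\sum_{C\oplus H_2=\G[p]}\varphi_C^*f\bigl(\G/C,\ \varphi_C(H_\bullet)\bigr),\\
 U_2f&=p^{-2}\sum_{C\oplus H_1=\G[p]}\varphi_C^*f\bigl(\G/C,\ \G[p]/C\subset p^{-1}(C\cap H_2)/C\bigr)&&(v\notin I),\\
 Tf&=p^{-2}\sum_{\substack{C\subset\G[p],\ \#C=p^2\\ C\ne H_2}}\varphi_C^*f\bigl(\G/C,\ p^{-1}(C\cap H_2)/C\bigr)&&(v\in I).
\end{align*}
We let $U_3$ be $p^{-k_v}$ times the pullback along $\varphi_{\G[p]}$. It is an automorphism of the integral spaces of forms.

Up to scalars these are the double coset operators of dominant diagonal matrices. The operators of a given level therefore commute. Their eigenvalues on an irreducible representation $\Pi_v$ are
\begin{equation}\label{eq:eigenvalues}
 U_1=\gamma,\qquad U_2=\gamma\alpha,\qquad U_3=\gamma\alpha\beta,\qquad T=\gamma(\alpha+p^{k_v-2}\beta),
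\end{equation}
where $(p\gamma,p^2\alpha,p^{k_v}\beta)$ is an ordering of the Frobenius eigenvalues of $\rec(\Pi_v)$. If these are distinct, then each ordering occurs at most once in the Iwahori invariants. All orderings occur in an irreducible unramified principal series.

\begin{lemma}\label{lem:hecke}
\begin{enumerate}[(a)]
\item These operators are induced by integral correspondences on $(X_I,\cS^\kappa)$.
\item Let $k_v=2$, and put $V=T-U_2$ on the locus where $\G_v$ is ordinary. Then $U_2V=U_1U_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A one-dimensional $p$-divisible group over an algebraically closed field has finitely many subgroup schemes of a given order. So each correspondence extends by normalization to one whose projections $c_1,c_2$ to $Z_I$ are finite. At the cusps, take the closure in $Z_I\times Z_I$ and use that the boundary is finite over $\OO$. Since $Z_I$ is normal, the trace along $c_1$ gives a map $c_{1*}c_2^*\cS^\kappa\to\cS^\kappa$. Its divisibility by $p$ can be tested at the generic points of the special fiber, which are ordinary.

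At such a point let $\mu\subset\G[p]$ be the multiplicative subgroup. If $\mu\subset C$, then $\varphi_C^*$ is $p^{k_v}$ times a unit. Otherwise $C$ is \'etale and $\varphi_C^*$ is a unit. The \'etale subgroups with a given image of order $p^j$ in $\G[p]/\mu$ are obtained by adjoining $p$th roots of $j$ Serre--Tate coordinates. The trace of this extension is divisible by $p^j$. This proves integrality outside $B_v$. The formulas also show that a point outside $B_v$ is sent to points outside $B_v$. Hence the divisor $c_2^*B$ does not meet $c_1^{-1}(X_I)$.

(b) The operator $V$ is $p^{-2}$ times the sum over the $p$ subgroups $C\ne H_2$ of order $p^2$ that contain $\mu$. So $U_2V$ is $p^{-4}$ times a sum over pairs $C'\subset C$, where $C$ is a complement of $\mu$ and $C'$ is a complement of $H_2$. The corresponding term has kernel $p^{-1}C'$ and the level structure of the term $C'$ of $U_1U_3$. Each $C'$ lies in $p$ subgroups $C$. The normalizing factor of $U_1U_3$ is $p^{-3}$, so the two sides agree.
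\end{proof}

\subsection{Ordinary cohomology}\label{sec:ordinary}

Put $u_v=U_{1,v}$ for $v\in I$ and $u_v=U_{2,v}$ for $v\notin I$. Let $u=\prod u_v$.

\begin{proposition}\label{prop:control}
Suppose that $k_v\ge2$ for $v\in I$ and $k_v\ge3$ for $v\notin I$. Then $H^i(X_I,\cS^\kappa)$ is a union of finite $u$-stable $\OO$-modules, and the image of the projector $\lim u^{n!}$ is finite over $\OO$.
\end{proposition}

\begin{proof}
We claim that $u$ maps $\cS^\kappa(mB)$ to $\cS^\kappa((m-1)B)$ for $m\ge3$. The operator $u_v$ does not change the pole order along $B_w$ for $w\ne v$. So it suffices to consider $u_v$ at a generic point of $B_v$. A term with $C$ \'etale is evaluated at a point outside $B_v$, and so has denominator at most $p^2$. A term with $\mu\subset C$ carries the factor $p^{k_v-1}$ if $v\in I$, and the factor $p^{k_v-2}$ if $v\notin I$. Both are divisible by $p$, which proves the claim.

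Now $H^i(X_I,\cS^\kappa)$ is the direct limit of the finite modules $H^i(Z_I,\cS^\kappa(mB))$. By the claim, the transition maps for $m\ge3$ are bijective on the image of the projector.
\end{proof}

The \emph{ordinary part} is the summand of this image on which all $U_{1,v}$ are invertible as well. Note that $H^i(X_I,\cS^\kappa)[1/p]$ is the classical coherent cohomology of $\omega^\kappa(-\partial)$.

We also need coefficients. Let $K_1^p\subset K^p$ be a normal subgroup whose quotient $\Delta$ is an abelian $p$-group. It contains all unipotent elements of $K^p$, so the corresponding cover of toroidal compactifications is \'etale. An $\OO[\Delta]$-module $N$ of finite length thus defines a local system on the toroidal compactification. Let $\cS(N)$ be the direct image of $\omega^{(2,\dots,2)}(-\partial)\otimes N$. By Lan's theorem this is an exact functor of $N$.

For $I=\emptyset$ we allow modules over $\Lambda[\Delta]$, where
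\[
 \Lambda=\OO[[(1+p\ZZ_p)^\Sigma]]=\OO[[t_v:v\in\Sigma]] .
\]
As in \cite{Hida}, the local system is then formed with the Igusa tower of trivializations of the multiplicative parts of the $\G_v$. If $\kappa\equiv2\pmod{p-1}$ and $\Lambda$ acts on $N=\OO/\varpi^n$ through $x\mapsto\prod x_v^{k_v-2}$, then $\cS(N)=\cS^\kappa/\varpi^n$.

Multiplication by $\prod_{v\notin I}h_v$ gives an isomorphism on $X_I$
\begin{equation}\label{eq:shift}
 \cS/\varpi\cong\cS^\kappa/\varpi,\qquad k_v=2\ \ (v\in I),\qquad k_v=p+1\ \ (v\notin I).
\end{equation}
It commutes with all operators, because \'etale isogenies preserve Hasse invariants. By Proposition \ref{prop:control} and d\'evissage, the ordinary part $H^i_I(N)$ of $H^i(X_I,\cS(N))$ is defined and has finite length. These groups form a cohomological functor of $N$. We put
\[
 \widehat H_I=\Bigl(\varprojlim_n H^0_I(\OO/\varpi^n)\Bigr)[1/p],
\]
where $\Delta$ and the weight group act trivially on $\OO/\varpi^n$. For $I=\Sigma$, Proposition \ref{prop:control} applies in weight $2$. This has the following consequence.

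\begin{corollary}\label{cor:classical}
The space $\widehat H_\Sigma$ is the ordinary part of the space $H^0(Z_\Sigma,\cS)[1/p]$ of classical cusp forms of weight $2$.
\end{corollary}

\subsection{Galois representations in weight $2$}

The next proposition is proved by the usual congruence argument. For its unramified part, see also \cite{GK}.

\begin{proposition}\label{prop:galois}
Let $\Pi$ have weight $2$ and be unramified above $p$. Then there is a continuous semisimple $r_p(\Pi):G_F\to\GL_3(\QQbar_p)$ that agrees with $\rec(\Pi_w)$ up to semisimplification for all $w\nmid p$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:known} there is an eigenform $f\in H^0(\Sh^*,\cS)$ that belongs to $\Pi$ and is nonzero modulo $\varpi$. Multiply $f$ by a high $p$-power of $\prod h_v$, which is defined modulo $p^n$. The divisor $\sum D_v$ is ample, so the product lifts to a cusp form of regular weight. Theorem \ref{thm:known}.(d) gives a pseudocharacter with values in the tame Hecke algebra of that weight. Its eigenvalue on $f$ is a pseudocharacter $\tau_n:G_F\to\OO/p^n$. The $\tau_n$ converge to the trace of a representation $r_p(\Pi)$.

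Let $w$ be split and let $g$ lie in the Weil group of $F_w$. The function $\pi_w\mapsto\tr\rec(\pi_w)(g)$ is given by an element $z$ of the Bernstein center \cite[Lemma 3.2]{Scholze}. At our fixed level, some multiple $p^az$ is an integral Hecke operator. In regular weight it equals $p^a$ times the value of the pseudocharacter at $g$. Therefore $p^a\tau_n(g)\equiv p^az(\Pi_w)\pmod{p^n}$ for all $n$, as required.

If $w$ is not split, choose a totally real quadratic extension of $F^+$ that is split above $p$ and has completion $F_w$ at the place below $w$. Then apply the split case to the base change of $\Pi$.
\end{proof}

\begin{corollary}\label{cor:localglobal}
If $A$ is automorphic and corresponds to $\Pi$, then $\rec(\Pi_w)$ is the Frobenius semisimple Weil--Deligne representation of the system $r_A$ at every finite place $w$.
\end{corollary}

\begin{proof}
Proposition \ref{prop:galois}, for a suitable $p$, gives this up to semisimplification. The Weil--Deligne representation of an abelian variety is pure, so it corresponds to a generic representation of $\GL_3(F_w)$. The representation $\Pi_w$ is generic too, and a generic representation is determined by its cuspidal support.
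\end{proof}

\begin{lemma}\label{lem:descent}
Let $F_1^+/F^+$ be a solvable totally real Galois extension in which $p$ splits completely, and put $F_1=EF_1^+$. Let $r:G_F\to\GL_3(\QQbar_p)$ satisfy $r^c\cong r^\vee\epsilon^{-2}$. Suppose that $r|_{G_{F_1}}$ is irreducible and isomorphic to $r_p(\Pi_1)$, with $\Pi_1$ of weight $2$ and unramified above $p$. Then $r\cong r_p(\Pi)$ for some $\Pi$ of weight $2$ that is unramified above $p$.
\end{lemma}

\begin{proof}
We may assume that the extension is cyclic of prime degree. By \cite{AC}, $\Pi_1$ is the base change of a cuspidal $\Pi$, and $\Pi^c\cong\Pi^\vee\otimes\eta$ for a character $\eta$ of $\Gal(F_1/F)$. By \cite[Lemma A.2.5]{BLGGT} we can write $\eta^{-1}=\chi\chi^c$, with $\chi$ of finite order and unramified above $p$. Then $\Pi\otimes\chi$ has weight $2$, and $r_p(\Pi\otimes\chi)\otimes\chi^{-1}$ agrees with $r$ on $G_{F_1}$. Hence $r$ corresponds to a twist of $\Pi$ by a character of $\Gal(F_1/F)$. This twist is conjugate self-dual by strong multiplicity one.
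\end{proof}

\section{Doubling and gluing}\label{sec:doubling}

\subsection{Doubling}

Fix $v\in\Sigma$. In this subsection all Hecke operators are taken at $v$, and we write $h=h_v$ and $D=D_v$.

\begin{proposition}\label{prop:cartier}
Let $W$ be as in Lemma \ref{lem:geometry}.(b), with the cusps removed. Let $g$ be a section of $\omega^\kappa$ on $W_{\overline\FF}$, where $k_v=2$. Suppose that on $W\setminus D$ each of $U_1$, $U_2$ and $V$ multiplies $g$ by a nonzero scalar. Then $g=0$.
\end{proposition}

\begin{proof}
\textbf{Claim 1:} The section $g$ vanishes on $D$.

\emph{Proof:} We work in the formal neighborhoods of the points of $W\cap D$. Each is the product of the two-dimensional deformation space of $\G=\G_v$ with a second factor, on which the operators at $v$ act trivially. Differentials and the Frobenius map $\Fr$ are taken relative to the second factor.

The Kodaira--Spencer map gives $\Omega^2\cong\omega_v^3\otimes(\det\mathbb D)^{-1}$, where $\mathbb D$ is the Dieudonn\'e crystal of $\G$. The crystal $\det\mathbb D$ is constant on our neighborhoods, and an isogeny acts on it by its degree times a constant unit. Consequently, on $\omega_v^3\cong\Omega^2$ the normalized traces that define $U_1$ and $U_2$ are, up to constant units, the trace maps on top differential forms. We regard $g/h$ as a section of $\Omega^2(D)\otimes\omega_v^{-p}$. Near a point $x$ we write
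\[
 g/h=\eta\otimes e^{-p},
\]
where $e$ is a basis of $\omega_v$ and $\eta$ has a logarithmic pole along $D$.

For $U_2$ the trace is taken along $\Fr$, and the isogeny is the Verschiebung, which acts on $\omega_v$ by $h$. Near the image of $x$, the section $U_2g$ is therefore $\tr_{\Fr}(\eta)$ times a basis of $\omega_v^{-1}$. It is regular, being a multiple of $g$. The Cartier operator commutes with residues, so
\begin{equation}\label{eq:residue}
 \tr_{\Fr}(\Res_D\eta)=0 .
\end{equation}

At a point of $D$ the group $\G[p]$ has exactly one \'etale subgroup of order $p$. Hence $U_1$ is locally the trace along the single map $\phi:(\G,H_2)\mapsto\G/H_2$, which is finite flat of degree $p^2$. The isogeny that occurs in $U_1$ is \'etale. It preserves $h$, so $\phi^*D=D$, and it acts on $e$ by a unit. Near $\phi(x)$ we thus find that $(U_1g)/h$ is $\tr_\phi(a^p\eta)$ times a basis of $\omega_v^{-p}$, for some unit $a$. Along $D$ the subgroup $H_2$ is the kernel of the square of Frobenius, so $\phi|_D=\Fr^2$. The residue of $\tr_\phi(a^p\eta)$ is therefore
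\[
 \tr_{\Fr}\tr_{\Fr}(a^p\Res_D\eta).
\]
This vanishes by \eqref{eq:residue}, because $a^p$ is a pullback under $\Fr$. So $U_1g$ vanishes on $D$, and hence so does $g$.

\smallskip
\textbf{Claim 2:} If $g$ vanishes to order at least $m\ge1$ along $D$, then $Vg$ vanishes to order greater than $m$.

\emph{Proof:} Extend the order of vanishing along a component of $W\cap D$ to a valuation $\mathrm{ord}$ on the algebraic closure of the function field. Consider the term of $Vg$ that belongs to a subgroup $C$. Let $b$ be the differential of the complementary isogeny $\G/C\to\G$, whose kernel is $\G[p]/C$. Then $p^{-1}\varphi_C^*=b^{-1}$ on $\omega_v$, so the term equals $b^{-2}g(\G/C)$. Moreover $h(\G/C)=b^{p-1}h(\G)$.

We have $\mathrm{ord}(b)>0$. Otherwise $\G[p]/C$ and $\G[p]/H_2$ would be two distinct \'etale quotients over the valuation ring, whereas the \'etale part of $\G$ has height one along $D$. By Lemma \ref{lem:hecke}.(a) the point $\G/C$ specializes to $W\cap D$. The term therefore has order at least
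\[
 m+\bigl(m(p-1)-2\bigr)\,\mathrm{ord}(b)>m .
\]

The two claims show that $g$ vanishes to infinite order along $D$. By Lemma \ref{lem:geometry}.(b) it is zero.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $U_1,U_2,U_3$ be commuting operators on a vector space over an algebraically closed field. Let $\mathcal H$ be a finite-dimensional subspace on which $U_1$ and $U_3$ act invertibly. Let $T$ be an endomorphism of $\mathcal H$ that commutes with $U_1$ and $U_3$ and satisfies $U_2(T-U_2)=U_1U_3$ on $\mathcal H$. If the map $(f,g)\mapsto f+U_2g$ is not injective on $\mathcal H^2$, then $\mathcal H$ contains a common eigenvector of $U_1$, $U_2$ and $T-U_2$ with nonzero eigenvalues.
\end{lemma}

\begin{proof}
The map intertwines $U_2$ with the automorphism $X(f,g)=(-U_1U_3g,\,f+Tg)$ of $\mathcal H^2$. Its kernel is stable under $X$, $U_1$, $U_3$, and hence under $T=X+U_1U_3X^{-1}$. Let $(f,g)$ be a common eigenvector in the kernel. The second coordinate of $X(f,g)$ shows that $f$ is a multiple of $g$. So $g\ne0$, and $U_2g=-f$ is a multiple of $g$. The eigenvalues are nonzero because $U_2(T-U_2)g=U_1U_3g$.
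\end{proof}

\begin{corollary}\label{cor:doubling}
For $v\in I$ and every $\OO[\Delta]$-module $N$ of finite length, the map
\[
 H^0_I(N)^2\to H^0_{I\setminus\{v\}}(N),\qquad(f,g)\mapsto f+U_{2,v}\,g,
\]
is injective.
\end{corollary}

\begin{proof}
The image is ordinary, because the operator $X$ above is invertible. By d\'evissage we may assume that $N=\FF$. Now apply Lemma \ref{lem:linear}, and Proposition \ref{prop:cartier} with $W=X_{\{v\},\FF}$.
\end{proof}

\subsection{Gluing}

\begin{proposition}\label{prop:gluing}
Fix a system of tame Hecke eigenvalues, and let $\cN_I\subset\widehat H_I$ be its eigenspace. Suppose that $\cN_\emptyset\ne0$, and that $\cN_\emptyset=\cN_{\{v\}}+U_{2,v}\,\cN_{\{v\}}$ for every $v\in\Sigma$. Then $\cN_\Sigma\ne0$.
\end{proposition}

\begin{proof}
For $f\in\cN_\emptyset$ let $\partial_wf$ be the polar part of $f$ along $D_w$, formed modulo each $\varpi^n$ after clearing denominators. The sheaves of polar parts are flat over $\OO/\varpi^n$, so $\partial_wf=0$ means that these polar parts all vanish. The scheme $X_\Sigma$ is smooth away from the cusps, so sections modulo $\varpi^n$ extend across subsets of codimension two of the special fiber there. Hence $\cN_I$ is the common kernel of the $\partial_w$ with $w\in I$.

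Let $v\ne w$. The operators at $v$ commute with $\partial_w$ and with $h_w$. We claim that $(f,g)\mapsto f+U_{2,v}\,g$ is injective on $(\partial_w\cN_{\{v\}})^2$. If not, then after enlarging $\OO$, Lemma \ref{lem:linear} gives an eigenvector in $\partial_w\cN_{\{v\}}$. Scale it to be integral and nonzero modulo $\varpi$. Its eigenvalues are integral and divide the unit $U_1U_3$, so they are units. If its reduction has pole order $m$, multiply it by $h_w^m$ and restrict to $D_w$. The result is a nonzero section on $D_w\cap X_{\{v,w\}}$ of the kind excluded by Proposition \ref{prop:cartier}. This proves the claim.

Now let $0\ne f\in\cN_I$ and $v\notin I$. Write $f=f_0+U_{2,v}f_1$ with $f_0,f_1\in\cN_{\{v\}}$. By the claim, $\partial_wf_0=\partial_wf_1=0$ for all $w\in I$. So $\cN_{I\cup\{v\}}\ne0$, and we conclude by induction.
\end{proof}

\section{Automorphy lifting}\label{sec:lifting}

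\subsection{The statement}

We recall from \cite[Definition 2.5.1]{CHT} that a subgroup $H\subset\GL_3(\FF)$ is \emph{big} if the following holds. It has no quotient of order $p$, and $H^0(H,\mathfrak{sl}_3)=H^1(H,\mathfrak{sl}_3)=0$. Moreover, for every irreducible submodule $W\subset\mathfrak{gl}_3$ some element of $H$ has a simple eigenvalue whose projector $e$ satisfies $eWe\ne0$.

\begin{theorem}\label{thm:lifting}
Let $p\ge5$ split completely in $F$. Let $r:G_F\to\GL_3(\QQbar_p)$ be continuous and almost everywhere unramified, with $r^c\cong r^\vee\epsilon^{-2}$. Assume the following.
\begin{enumerate}[(a)]
\item $r$ is separated at all $v\in\Sigma$.
\item $\bar r\cong\bar r_p(\Pi')$ for some $\Pi'$ of weight $2$ such that $\Pi'_v$ is separated for all $v\in\Sigma$.
\item $\bar r(G_{F(\zeta_p)})$ is big, and its commutator subgroup contains an element that does not have the eigenvalue $1$.
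\end{enumerate}
Then $r$ is automorphic.
\end{theorem}

The proof occupies the rest of this section. By Lemma \ref{lem:descent} we may pass to a solvable totally real extension in which $p$ splits completely and which does not change the image of $\bar r\oplus\bar\epsilon$. So we assume that $d\ge2$ and that $F/F^+$ is unramified at all finite places. We also assume that $r$ and $\Pi'$ are unramified outside $p$ and $P\cup P^c$, for a finite set $P$ of split places with $P\cap P^c=\emptyset$. Finally, for $w\in P$ we assume that $q_w\equiv1\pmod p$, that $\bar r|_{G_{F_w}}$ is trivial, that inertia acts unipotently in $r$, and that $\Pi'_w$ has an Iwahori-fixed vector.

\subsection{Local deformation rings}

Fix $v\in\Sigma$. Consider lifts $\varrho$ of $\bar r\bar\epsilon^{\,2}|_{G_{F_v}}$, together with units $\alpha,\beta,\gamma$ and a character $\theta$ of $1+p\ZZ_p$. Put $\chi_2=\lambda(\alpha)$ and $\chi_3=\lambda(\beta)\,\theta(\langle\epsilon\rangle)^{-1}$, where $\langle\epsilon\rangle$ is the pro-$p$ part of $\epsilon$. We require that $\varrho$ has a stable direct summand of rank one with character $\epsilon\lambda(\gamma)$, and that the quotient $\sigma$ satisfies
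\begin{equation}\label{eq:ordinary}
 \tr\sigma=\chi_2+\chi_3,\qquad
 \bigl(\sigma(g)-\chi_2(g)\bigr)\bigl(\sigma(g')-\chi_3(g')\bigr)=0\quad\text{for all }g,g'.
\end{equation}
The summand is determined by $\varrho$, because $\bar\epsilon$ is ramified and $\bar\sigma$ is not. These conditions are closed. They define a $\OO[[t_v]]$-algebra $R_v$, which has one complete local factor for each ordering of the Frobenius eigenvalues of $\bar\sigma$. Here $t_v=0$ means that $\theta=1$. Put
\[
 \delta_v=(\alpha-\beta)(\alpha-\gamma)(\beta-\gamma)\in R_v .
\]

By class field theory, the maximal abelian pro-$p$ quotient of the inertia group of $\QQ_p$ is topologically generated by the Frobenius conjugates of one element $g_1$. Put $\nu=\sigma(g_1)-1$, and let $\Phi$ be the image under $\sigma$ of a Frobenius lift. Modulo $t_v$, the relations \eqref{eq:ordinary} show that $\sigma-1$ is additive on inertia. Hence $\sigma$ is determined by $\Phi$ and $\nu$, and
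\begin{equation}\label{eq:matrices}
 \det(X-\Phi)=(X-\alpha)(X-\beta),\qquad\nu^2=0,\qquad\Phi\nu=\alpha\nu,\qquad\nu\Phi=\beta\nu .
\end{equation}
Let $R'_v$ be the quotient of $R_v$ by $t_v$ and the entries of $(\alpha-\beta)\nu$.

\begin{lemma}\label{lem:local}
\begin{enumerate}[(a)]
\item We have $\dim R_v/(\varpi,t_v)\le12$ and $\dim R'_v/\varpi\le11$.
\item There is a quotient $R_v^\cris$ of $R'_v$ with $R_v^\cris[1/\delta_v]=R'_v[1/\delta_v]$. Each of its local factors is flat over $\OO$ of relative dimension $11$, has geometrically integral fibers, and has $\delta_v\ne0$ modulo $\varpi$. The ring $R_v^\cris[1/p\delta_v]$ is regular.
\item The kernel of $R_v[1/\delta_v]\to R_v^\cris[1/\delta_v]$ is locally generated by $t_v$ and one further element $x_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Over $\FF$, the equations \eqref{eq:matrices} define a scheme of dimension $6$ in the variables $(\Phi,\nu,\alpha,\beta,\gamma)$. Indeed, the locus $\nu=0$ has dimension $5$, and for $\nu\ne0$ the matrix $\Phi$ lies in the Borel subgroup determined by $\nu$. The subscheme $(\alpha-\beta)\nu=0$ has dimension $5$.

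Given $\sigma$ and $\gamma$, the lift $\varrho$ is determined by the position of the stable line, which gives two variables, and by a cocycle with values in $\Hom(\sigma,\epsilon\lambda(\gamma))$. Local Galois cohomology is computed by a perfect complex. So the cocycles form a linear scheme, and by Tate's duality and Euler characteristic formula its fibers have dimension $4+e$, where $e=\dim\Hom_{G_{F_v}}(\lambda(\gamma),\sigma)$. The condition $e\ge1$ forces $\gamma\in\{\alpha,\beta\}$, which lowers both of the above dimensions by one. The condition $e=2$ forces $\nu=0$ and $\Phi=\gamma$, which leaves dimension $1$. The total dimensions are therefore at most $6+2+4$ and $5+2+4$.

(b) Impose $t_v=0$ and $\nu=0$. Then the cocycle has values in $W_0(1)$ for an unramified module $W_0$ of rank $2$. Kummer theory and the valuation give a map $H^1(G_{F_v},W_0(1))\to W_0^{\Frob=1}$. Let $R_v^\cris$ be the quotient on which the class of the cocycle maps to zero. The target is killed by $(\alpha-\gamma)(\beta-\gamma)$. This proves the first assertion. It also shows that $r$, with either ordering, gives a point of $R_v^\cris$.

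For finite $W_0$ the kernel of this map is $(\ZZ_p^{\rm nr}\otimes W_0)^{\Frob=1}$. This is an exact functor of $W_0$ that preserves length. The permitted cocycles therefore form a free module of rank $4$, compatibly with base change. So each local factor of $R_v^\cris$ is a power series ring in six variables over a completion of the hypersurface $\det(\Phi-\alpha)=0$ in the variables $(\Phi,\alpha,\gamma)$. This hypersurface is the product of a plane with the cone of singular $2\times2$ matrices. Its fibers are geometrically normal, and it is smooth where $\alpha\ne\beta$. The remaining assertions follow.

(c) Modulo $t_v$ and with $\alpha-\beta$ inverted, $\nu$ is a homomorphism from one eigenline of $\Phi$ to the other. Its entries therefore generate a locally principal ideal.
\end{proof}

For $w\in P$ let $\chi_w$ be a triple of characters of order dividing $p$ of the multiplicative group of the residue field. Let $R_w^\chi$ classify the lifts of $\bar r|_{G_{F_w}}$ on which inertia has the characteristic polynomial given by $\chi_w$. We use two choices: the trivial one $\chi=1$, and a choice $\chi=\chi_0$ in which each triple consists of distinct characters. By \cite[Proposition 3.1]{Taylor08}, the two rings agree modulo $\varpi$, and their irreducible components have dimension $10$ and are not contained in the special fiber. Each generic point of $\Spec R_w^1/\varpi$ lies on a unique component of $\Spec R_w^1$. The scheme $\Spec R_w^{\chi_0}$ is irreducible. Its generic fiber is regular, since there Frobenius centralizes a regular semisimple generator of inertia.

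\subsection{Modules of ordinary forms}

Let $K^p$ be an Iwahori subgroup at the places in $P$ and hyperspecial elsewhere. Let $\m$ be the maximal ideal of the tame Hecke algebra that corresponds to $\bar r$ under \eqref{eq:heckepoly}. The results of this subsection also hold after shrinking $K^p$ at a finite set $Q$ of further places and localizing at Hecke operators at $Q$.

Every discrete $\pi$ as in Theorem \ref{thm:known} that belongs to $\m$ has cuspidal base change. Otherwise there would be a character of $G_F$ whose value at each $g$ is an eigenvalue of $\bar r(g)$. This contradicts hypothesis (c) of Theorem \ref{thm:lifting}.

Let $\Delta$ be as in Section \ref{sec:ordinary}. The functors $H^0_I(-)_\m$ are left exact and have values of finite length. Hence there are a finite $\Lambda[\Delta]$-module $M$ and finite $\OO[\Delta]$-modules $M_v^0$ with
\[
 H^0_\emptyset(N)_\m=\Hom(M,N),\qquad H^0_{\{v\}}(N)_\m=\Hom(M_v^0,N).
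\]
Put $M_v=M_v^0\oplus M_v^0$. Corollary \ref{cor:doubling} gives a surjection $M\to M_v$. It is equivariant for all Hecke operators, where $U_{2,v}$ acts on $M_v$ through the operator $X$ of Lemma \ref{lem:linear}.

\begin{proposition}\label{prop:balanced}
The module $M$ is free over $\Lambda[\Delta]$. The module $M_v$ is the cokernel of a square matrix over $\OO[\Delta]$.
\end{proposition}

\begin{proof}
The functor $H^0_\emptyset$ is exact by Lemma \ref{lem:geometry}.(a), so $M$ is free.

Put $h^i=\dim H^i_{\{v\}}(\FF)_\m$. A minimal presentation of $M_v^0$ has $h^0$ generators and $\dim\Ext^1(M_v^0,\FF)$ relations. By embedding $\FF$ in its injective hull we see that $\Ext^1(M_v^0,\FF)$ injects into $H^1_{\{v\}}(\FF)_\m$. So it suffices to show that $h^1\le h^0$.

On $X_{\{v\}}$ the sheaf $\cS/\varpi$ is resolved by the sheaf of sections with poles along $D_v$ and the sheaf of their polar parts. Both are acyclic by Lemma \ref{lem:geometry}.(a). Hence $h^2=0$. Let $\kappa$ be as in \eqref{eq:shift} for $I=\{v\}$, and let $H^i$ be the ordinary part of $H^i(X_{\{v\}},\cS^\kappa)_\m$. These modules are finite by Proposition \ref{prop:control}, and $H^2=0$ by Nakayama's lemma. It follows that
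\[
 h^0-h^1=\dim H^0[1/p]-\dim H^1[1/p].
\]

Since $d\ge2$, the weight $\kappa$ is not parallel. The constant term of a form near a cusp is invariant under a subgroup of finite index of $\OO_{F^+}^\times$, which acts on it through a nontrivial character. So in characteristic $0$ the sheaves $\omega^\kappa$ and $\omega^\kappa(-\partial)$ have the same direct image on $Z_{\{v\}}$. By the Leray spectral sequence, $H^1(\omega^\kappa(-\partial))\to H^1(\omega^\kappa)$ is injective. By a theorem of Harris \cite[Theorem 2.7]{Harris}, the image of this map is a Hecke subquotient of the $\bar\partial$-cohomology of the discrete spectrum.

Now use parts (b) and (c) of Theorem \ref{thm:known}. Exactly one $k_u$ equals $2$. So each finite part $\pi_f$ that belongs to $\m$ occurs at most once in degree $1$, and it occurs exactly once in the space of holomorphic cusp forms. Hence $\dim H^1[1/p]\le\dim H^0[1/p]$.
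\end{proof}

Take $\Delta$ to be the maximal $p$-quotient of the product of the Iwahori subgroups at $P$. Write $M^\chi$ and $M_v^\chi$ for the $\chi$-coinvariants. Let $R^\chi$ be the ring that classifies polarized deformations of $\bar r$ in the sense of \cite[Section 2]{CHT}, unramified outside $p$ and $P\cup P^c$ and of type $R_w^\chi$ at $w\in P$, together with data $(\alpha_v,\beta_v,\gamma_v,\theta_v)$ that define a point of $R_v$ for each $v\in\Sigma$. The polarization has the sign required in \cite{CHT}, because the dimension $3$ is odd.

\begin{lemma}\label{lem:action}
The ring $R^\chi$ acts $\Lambda$-linearly on $M^\chi$, compatibly with \eqref{eq:heckepoly} and with
\[
 U_{1,v}=\gamma_v,\qquad U_{2,v}=\gamma_v\alpha_v,\qquad U_{3,v}=\gamma_v\alpha_v\beta_v .
\]
On the quotient $M_v^\chi$ all $t_u$ vanish, and $R_v$ acts through $R'_v$.
\end{lemma}

\begin{proof}
Consider the weights $\kappa\equiv2\pmod{p-1}$ with all $k_u\ge3$. They are Zariski dense in $\Spec\Lambda$. By Proposition \ref{prop:control}, the specialization of $M^\chi$ at $\kappa$ is dual to a lattice of classical ordinary cusp forms. For a representation $\Pi$ that occurs there, the Frobenius eigenvalues at $v$ have valuations $1<2<k_v$ by \eqref{eq:eigenvalues}. So the ordinary part of $\Pi_v$ is a line, and the Hecke algebra acts semisimply. These valuations are also the Hodge--Tate weights. By weak admissibility, $r_p(\Pi)|_{G_{F_v}}$ is upper triangular with diagonal $\epsilon^{-1}\lambda(\gamma_v)$, $\epsilon^{-2}\lambda(\alpha_v)$, $\epsilon^{-k_v}\lambda(\beta_v)$.

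Since $M^\chi$ is free over $\Lambda$, its Hecke algebra embeds in the product of these classical points. Since $\bar r$ is absolutely irreducible, the $r_p(\Pi)$ glue to a polarized representation over the tame Hecke algebra, as in \cite[Proposition 3.4.4]{CHT}. The local conditions are closed and hold at the classical points. This gives the action.

The module $M_v^\chi$ has an involution, dual to $f+U_2g\mapsto f+(T-U_2)g$. It commutes with the tame operators and with $U_{1,v}$ and $U_{3,v}$. It conjugates $U_{2,v}$ to $T-U_{2,v}=\gamma_v\beta_v$. So it fixes $\Phi$ and $\nu$, and exchanges $\alpha_v$ and $\beta_v$. The relation $\Phi\nu=\alpha_v\nu$ therefore implies $\Phi\nu=\beta_v\nu$ on $M_v^\chi$. Hence $(\alpha_v-\beta_v)\nu$ acts as zero.
\end{proof}

\subsection{Patching}

\begin{proposition}\label{prop:patching}
For a suitable integer $m\ge3d$, put
\[
 S_\infty=\Lambda[[z_1,\dots,z_{m+9(d+\#P)}]],\qquad
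 R_\infty^\chi=\Bigl(\widehat{\bigotimes}_{v\in\Sigma}R_v\ \widehat\otimes\ \widehat{\bigotimes}_{w\in P}R_w^\chi\Bigr)[[y_1,\dots,y_{m-3d}]] .
\]
For $\chi\in\{1,\chi_0\}$ there are homomorphisms of $\Lambda$-algebras $S_\infty\to R_\infty^\chi\twoheadrightarrow R^\chi$ whose composite kills the $z_i$. There are also $R_\infty^\chi$-modules $M_\infty^\chi$, with quotients $M_{v,\infty}^\chi$ for $v\in\Sigma$, such that the following holds.
\begin{enumerate}[(a)]
\item $M_\infty^\chi$ is finite free over $S_\infty$.
\item $M_{v,\infty}^\chi$ is the cokernel of a square matrix over $S_\infty/(t_u:u\in\Sigma)$, and $R_v$ acts on it through $R'_v$.
\item Dividing by the $z_i$ gives back the maps $M^\chi\to M_v^\chi$ of $R^\chi$-modules.
\item Modulo $\varpi$, the maps $M_\infty^\chi\to M_{v,\infty}^\chi$ of $R_\infty^\chi$-modules do not depend on $\chi$.
\end{enumerate}
\end{proposition}

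\begin{proof}
This is the Taylor--Wiles--Kisin construction of \cite[Section 4]{Taylor08}, with the quotients $M_v^\chi$ carried along. We check its inputs.

By bigness and \cite[Proposition 2.5.9]{CHT}, for each $n$ there is a set $Q$ of $m$ split places with $q_w\equiv1\pmod{p^n}$, together with a simple eigenvalue $a_w$ of $\bar r(\Frob_w)$ for each $w\in Q$, with the following property. Allow ramification at $w$ in the character that lifts $a_w$, and add framings at $\Sigma\cup P$. Then the deformation ring is generated by $m-3d$ elements over the local rings.

At $w\in Q$ we use the parahoric subgroup of type $(2,1)$. We add the $p$-part of its $\GL_1$-factor to $\Delta$, and localize at the eigenvalue $a_w$ of the corresponding Hecke operator. Proposition \ref{prop:balanced} and Lemma \ref{lem:action} apply at this level. The new diamond operators act through inertia at $w$, as in \cite[Proposition 3.4.4]{CHT}.

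It remains to compare the parahoric level with the maximal level at $w$. Since $q_w\equiv1\pmod p$, the Iwahori--Hecke algebra over $\FF$ is $\FF[\ZZ^3\rtimes S_3]$. By Theorem \ref{thm:known}.(d), the module $H^0_\emptyset(\FF)_\m$ of Iwahori level is supported on the orderings of the eigenvalues of $\bar r(\Frob_w)$. The same is true of its submodule $H^0_{\{v\}}(\FF)_\m$. As $a_w$ is simple, such a module is induced from $S_2$ to $S_3$ from its $a_w$-summand. So projection identifies its $S_3$-invariants with the $S_2$-invariants of that summand. Taking these invariants is exact because $p>3$, so the comparison extends to all coefficients $N$.

Thus the coinvariants of the modules of level $Q$ under the new diamond operators are $M^\chi$ and $M_v^\chi$. In particular, the ranks of the free modules and the sizes of the minimal square presentations do not depend on $n$. We include these presentations in the patching data and pass to the limit.
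\end{proof}

Let $s=\dim S_\infty$ and $\delta=\prod\delta_v$. Let $R_\infty^{\cris,\chi}$ be the quotient of $R_\infty^\chi$ obtained by replacing each $R_v$ by $R_v^\cris$. Put
\[
 \cM^\chi=M_\infty^\chi\otimes R_\infty^{\cris,\chi}[1/\delta],\qquad
 \cM_v^\chi=M_{v,\infty}^\chi\otimes R_\infty^{\cris,\chi}[1/\delta],
\]
with tensor products over $R_\infty^\chi$.

\begin{proposition}\label{prop:support}
The module $\cM^1$ has full support in $\Spec R_\infty^{\cris,1}[1/\delta]$. For every $v\in\Sigma$ the surjection $\cM^1\to\cM_v^1$ is an isomorphism.
\end{proposition}

\begin{proof}
We fix a local factor of $R_\infty^\chi$ and suppress it from the notation. The properties of the local rings pass to completed tensor products by \cite[Lemma 3.3]{BLGHT}. So all components of $\Spec R_\infty^{\cris,\chi}$ have generic characteristic $0$ and dimension
\[
 1+11d+9\#P+(m-3d)=s-2d .
\]
For $\chi=\chi_0$ there is only one component, and it is generically reduced. For $\chi=1$ each generic point of the special fiber lies on a unique component. The element $\delta$ vanishes at none of these points.

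\smallskip
\textbf{Claim 1:} The modules $\cM^\chi$ and $\cM_v^\chi$ are maximal Cohen--Macaulay or zero.

\emph{Proof:} The module $M_\infty^\chi$ is Cohen--Macaulay of dimension $s$. By Lemma \ref{lem:local}.(c), $\cM^\chi$ is locally its quotient by the $2d$ elements $t_u,x_u$. The dimension drops by at least $2d$, so these elements form a regular sequence.

By Lemma \ref{lem:local}.(a), the dimension of $M_{v,\infty}^\chi$ is at most
\[
 1+(12d-1)+9\#P+(m-3d)=s-d-1 .
\]
The ring $S_\infty/(t_u)$ is regular of dimension $s-d$. So the square matrix in Proposition \ref{prop:patching}.(b) has nonzero determinant. Its cokernel is therefore zero or Cohen--Macaulay of dimension $s-d-1$. Where $\delta$ is invertible, it is killed by $x_v$. Hence $\cM_v^\chi$ is locally its quotient by the $d-1$ elements $x_u$ with $u\ne v$, and these again form a regular sequence.

In particular, both modules are $\varpi$-torsion free, and all their associated primes are minimal.

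\smallskip
\textbf{Claim 2:} We have $\cM_v^{\chi_0}\ne0$.

\emph{Proof:} By Theorem \ref{thm:known}, \eqref{eq:eigenvalues} and Corollary \ref{cor:classical}, the representation $\Pi'$ gives an eigenform $f\in\widehat H_\Sigma$. By Corollary \ref{cor:doubling}, the $2^d$ forms $\prod_{u\in J}U_{2,u}f$ with $J\subset\Sigma$ are linearly independent. Their span contains an eigenform for every ordering of the pairs $(\alpha'_u,\beta'_u)$ of $\Pi'$. Each of these eigenforms defines a point in the support of all the $M_{u,\infty}^1$. Since $\Pi'$ is separated, $\delta$ does not vanish at this point. So the point lies in $\Spec R_\infty^{\cris,1}[1/\delta]$, and one such point lies on our local factor. By Claim 1 the support of $\cM_v^1$ contains a whole component. Hence $\cM_v^{\chi_0}/\varpi=\cM_v^1/\varpi\ne0$.

\smallskip
\textbf{Claim 3:} The module $\cM^{\chi_0}$ has generic rank one.

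\emph{Proof:} Let $\eta$ be the generic point of $\Spec R_\infty^{\cris,\chi_0}$. The maximal ideal of $(R_\infty^{\chi_0})_\eta$ has $2d$ generators. By Claims 1 and 2, $(M_\infty^{\chi_0})_\eta$ is a nonzero Cohen--Macaulay module of dimension $2d$. So the ring is regular and the module is free.

The component of $\Spec R_\infty^{\chi_0}$ through $\eta$ thus lies in the support of $M_\infty^{\chi_0}$, and it is finite and surjective over $\Spec S_\infty$. It contains a point of characteristic $0$ with all $z_i=0$ and with a regular weight $\kappa$ as in the proof of Lemma \ref{lem:action}. The fiber of $M_\infty^{\chi_0}$ at this point is dual to the space of ordinary cusp forms of type $\chi_0$ that belong to a single $\Pi$. This space is a line. Indeed, Theorem \ref{thm:known} gives multiplicity one, the ordinary part of each $\Pi_u$ is a line, and for $w\in P$ the $\chi_0$-eigenspace in $\Pi_w$ is a line because the three characters are distinct. The claim follows by semicontinuity.

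\smallskip
By Claims 2 and 3, the surjection $\cM^{\chi_0}\to\cM_v^{\chi_0}$ is bijective at $\eta$. By Claim 1 it is an isomorphism of modules with full support. Reducing modulo $\varpi$, we find that $\cM^1/\varpi\to\cM_v^1/\varpi$ is an isomorphism of modules supported on the whole special fiber. Every component of $\Spec R_\infty^{\cris,1}[1/\delta]$ contains a point of the special fiber that lies on no other component. So $\cM^1$ has full support.

Let $\mathcal K$ be the kernel of $\cM^1\to\cM_v^1$. Since $\cM_v^1$ is $\varpi$-torsion free, $\mathcal K/\varpi=0$. The support of $\mathcal K$ is a union of components, and every component meets the special fiber. Hence $\mathcal K=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lifting}]
Let $\cN_I\subset\widehat H_I$ be the eigenspace for the tame eigenvalues of $r$. Since $r$ is separated, it defines $2^d$ points $y$ of $\Spec R_\infty^{\cris,1}[1/\delta]$, one for each ordering of the pairs $(\alpha_v,\beta_v)$. On $\cN_\emptyset$ the operator $\alpha_v$ satisfies the characteristic polynomial of $\Phi$, which is separable. So $\cN_\emptyset$ is the direct sum of the duals of the fibers of $M^1$ at the points $y$.

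By Propositions \ref{prop:patching}.(c) and \ref{prop:support}, these fibers are nonzero and equal to those of $M_v^1$. Hence
\[
 0\ne\cN_\emptyset\subset\widehat H_{\{v\}}\oplus U_{2,v}\widehat H_{\{v\}} .
\]
The tame operators preserve both summands, so $\cN_\emptyset=\cN_{\{v\}}+U_{2,v}\,\cN_{\{v\}}$. Proposition \ref{prop:gluing} and Corollary \ref{cor:classical} now give a classical cusp form of weight $2$ with the eigenvalues of $r$. Its base change $\Pi$ is cuspidal, because it belongs to $\m$.

At $v\in\Sigma$ the representation $\Pi_v$ has an Iwahori-fixed vector and Frobenius eigenvalues $p\gamma_v,p^2\alpha_v,p^2\beta_v$. No two of these have ratio $p$, so $\Pi_v$ is unramified. Thus $r\cong r_p(\Pi)$, and Lemma \ref{lem:descent} undoes the initial base change.
\end{proof}

\section{Potential automorphy and the functional equation}\label{sec:potential}

\subsection{Potential automorphy}

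We use the theorem of Moret-Bailly in the following form \cite[Proposition 2.1]{HSBT}. Let $\cT$ be a smooth geometrically connected variety over a number field. Suppose that nonempty open sets of local points are given at finitely many places. Then $\cT$ has a point over a finite Galois extension in which these places split completely, and this point lies in the given open sets at all places above them. The extension can be chosen linearly disjoint from any given finite extension.

\begin{theorem}\label{thm:potential}
Let $A$ be an abelian threefold over a totally real field $F^+$ such that $\End^0(A_{\QQbar})$ is an imaginary quadratic field. Then $A$ becomes automorphic over a finite totally real Galois extension of $F^+$.
\end{theorem}

\begin{proof}
After an isogeny we may assume that $\OO_E$ acts on $A_F$. Fix a polarization of $A$. Choose a large prime $p$ as in Lemma \ref{lem:primes}.(b).

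\smallskip
\emph{The moduli space.}
Over $F^+$-schemes, consider polarized abelian threefolds $A'$ with the following extra structure. There is an action $i$ of $\OO_E$, defined after base change to $F$, with $i(a)^c=i(\bar a)$. The degree of the polarization, the Rosati involution on $\OO_E$ and the multiplicities in the Lie algebra are those of $A$. Finally, there is an $\OO_E$-linear isomorphism $A'[p]\cong A[p]$.

Over $F$ this is a twisted form of a PEL moduli problem with full level $p$. By Galois descent it is represented by a smooth quasi-projective scheme over $F^+$. Let $\cT$ be the connected component that contains the point $A$. It is geometrically connected, and $\cT(\CC)$ is the quotient of the complex $2$-ball by a congruence subgroup of a unitary group. Weak approximation gives a maximal torus of this group that is compact at infinity and comes from a sextic field $E_0\supset E$. Its fixed point is a point $A_0\in\cT(\QQbar)$ with complex multiplication by $E_0$.

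Choose a large prime $q$ that splits completely in the following fields: $F$, $E_0$, a field of definition of the point $A_0$ and its endomorphisms, and the splitting fields of the polynomials $P_v$ of $A$ for $v\mid p$. Let $\q$ be a prime of $E$ above $q$. By strong approximation, the geometric monodromy group of $A'[\q]$ over $\cT$ contains $\SL_3(\FF_q)$.

Let $\cT'\to\cT$ be the finite \'etale cover that classifies orthogonal decompositions of $A'[q]$ into three free $\OO_E/q$-modules of rank one, with a cyclic ordering. It is defined over $F^+$. Geometrically, such a decomposition is a cyclically ordered triple of independent lines in $A'[\q]$. The group $\SL_3(\FF_q)$ permutes these triples transitively, so $\cT'$ is geometrically connected.

\smallskip
\emph{Local conditions.}
We specify nonempty open sets of local points of $\cT'$.
\begin{enumerate}[(i)]
\item At a real place we take all real points. The Weil pairing and $c$ define a nondegenerate symmetric form $\langle x,cy\rangle$ on $A[\q]$. An orthogonal basis for it gives a real point above $A$.
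\item At $v\mid p$, Frobenius is diagonalizable on $A[\q]$ by the choice of $q$. We take a neighborhood of a point above $A$ on which $A'$ has the same good reduction as $A$.
\item At $v\mid q$ we use $A_0$, with the decomposition given by the primes of $E_0$. Its reduction is good and ordinary. Its Frobenius lies in $E_0$, and does not lie in $E$ because the three slopes are not all equal. So its polynomial $P_v$ is separable. We take a neighborhood on which the reduction and the decomposed Galois module $A'[q]$ are constant.
\item The geometric monodromy group of $A'[\q]$ over $\cT'$ contains the group of monomial matrices of determinant one whose permutation lies in $\ZZ/3\ZZ$. For each element of this group, the Lang--Weil bound and Hensel's lemma give a further place, split in $F(\zeta_q)$, and an open set on which Frobenius is conjugate to that element.
\end{enumerate}
Moret-Bailly's theorem gives a totally real Galois extension $F_1^+/F^+$ and a point $A'\in\cT'(F_1^+)$ that satisfies these conditions. We take $F_1^+$ linearly disjoint from the Galois closure of the field cut out by $\bar r_{A,p}\oplus\bar\epsilon$. The primes $p$ and $q$ split completely in $F_1=EF_1^+$.

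\smallskip
\emph{The threefold $A'$ is automorphic.}
By (iv), the group $H=\bar\rho_{A',q}(G_{F_1(\zeta_q)})$ is monomial, maps onto $\ZZ/3\ZZ$, and contains all diagonal matrices of determinant one. We check hypothesis (c) of Theorem \ref{thm:lifting}, which is insensitive to the twist by $\psi$.

The order of $H$ is prime to $q$. The module $\mathfrak{gl}_3$ is the sum of the diagonal matrices and of two nonisomorphic irreducible modules, one for each $3$-cycle. Submodules of the diagonal part are detected by a regular diagonal element of $H$. An element $g\in H$ above a $3$-cycle has distinct eigenvalues, and it detects the other two modules because they contain $g$ and $g^{-1}$. So $H$ is big. Its commutator subgroup contains $\mathrm{diag}(a,a,a^{-2})$ for all $a\in\FF_q^\times$.

The permutation of the three summands cuts out a totally real cyclic cubic extension $F_2^+/F_1^+$. By (iii), the prime $q$ splits completely in $F_2=EF_2^+$. We have $\bar r_{A',q}=\Ind_{F_2}^{F_1}\bar\vartheta$ with $\bar\vartheta\bar\vartheta^c=\bar\epsilon^{\,-2}$. At the three places above an element of $\Sigma$, the character $\bar\vartheta$ is given on inertia by $\bar\epsilon^{\,-1},\bar\epsilon^{\,-2},\bar\epsilon^{\,-2}$. By \cite[Lemma A.2.5]{BLGGT} there is a character $\vartheta$ of $G_{F_2}$ with $\vartheta\vartheta^c=\epsilon^{-2}$ that is given there by $\epsilon^{-1},\epsilon^{-2},\epsilon^{-2}$. After multiplying by a Teichm\"uller lift we may assume that $\vartheta$ lifts $\bar\vartheta$.

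The automorphic induction $\Pi'$ of $\vartheta$ exists by \cite{AC}. It is cuspidal of weight $2$ and unramified above $q$. We claim that it is separated. Absolute values show that $\gamma\ne\alpha,\beta$. The ratio $\alpha/\beta$ is the value at a prime $\mathfrak Q\mid q$ of the quotient of two Galois conjugates of $\vartheta$. This Hecke character has a nonzero infinity type $(n_\tau)$. Its value generates the ideal $\prod\tau(\mathfrak Q)^{n_\tau}$. The ideals $\tau(\mathfrak Q)$ are pairwise coprime because $q$ splits completely. So $\alpha\ne\beta$.

By (iii) and Lemma \ref{lem:primes}.(a), $r_{A',q}$ is separated as well. Theorem \ref{thm:lifting} at the prime $q$ shows that $A'$ is automorphic.

\smallskip
\emph{Conclusion.}
Let $\Pi''$ correspond to $A'$. By (ii) and Corollary \ref{cor:localglobal} it is separated above $p$, and $\bar r_p(\Pi'')\cong\bar r_{A,p}|_{G_{F_1}}$. The image of $G_{F_1(\zeta_p)}$ lies between $\SL_3(\FF_p)$ and $\FF^\times\GL_3(\FF_p)$. It is big by \cite[Lemma 2.5.6]{CHT}, and its commutator subgroup is $\SL_3(\FF_p)$. Theorem \ref{thm:lifting} at the prime $p$ shows that $A$ is automorphic over $F_1^+$.
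\end{proof}

\subsection{The functional equation}

\begin{corollary}\label{cor:HW}
The Hasse--Weil conjecture holds for every $A$ as in Theorem \ref{thm:potential}.
\end{corollary}

\begin{proof}
Let $F_1^+$ be the extension given by the theorem. By Brauer's theorem, the trivial character of $\Gal(F_1/F)$ equals $\sum n_i\Ind_{L_i}^F\chi_i$, where $F_1/L_i$ is solvable and $\chi_i$ is one-dimensional. The representations $r_{A,p}$ are irreducible on every open subgroup. So Lemma \ref{lem:descent}, applied with a suitable $p$, shows that $r_A|_{G_{L_i}}$ corresponds to a cuspidal representation $\Pi_i$ of weight $2$. By Corollary \ref{cor:localglobal},
\[
 L(A,s)=L(\rho_A,s)=\prod_iL\bigl(\Pi_i\otimes\chi_i\psi^{-1},\,s-1\bigr)^{n_i},
\]
including the Euler factors at the bad places. The archimedean parameters also agree, by the definition of weight $2$. Gamma factors and global $\varepsilon$-factors are inductive, so the same identity holds for them.

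By Godement--Jacquet, each factor on the right has an analytic continuation and a functional equation. Since $H^1(A)^\vee\cong H^1(A)(1)$, their product gives $\xi(A,s)=w\,\xi(A,2-s)$ for a constant $w$. Applying this twice shows that $w=\pm1$.
\end{proof}

\begin{theorem}\label{thm:picard}
Let $Y$ be a Picard curve over a totally real field. Then $L(Y,s)$ has a meromorphic continuation to $\CC$ and satisfies the functional equation \eqref{eq:FE}.
\end{theorem}

\begin{proof}
We go through the cases of Lemma \ref{lem:cases}. In case (a), $L(Y,s)$ is the $L$-function of a representation of the global Weil group \cite{Yoshida}, for which the statement is classical. In case (b) it follows from the Hasse--Weil conjecture for elliptic curves and abelian surfaces over totally real fields \cite{Taylor02,BCGP}. Case (c) is Corollary \ref{cor:HW}.
\end{proof}

\end{document}
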